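# Non-uniqueness for the infinity Laplacian with a nonnegative source, and divergence of tug-of-war

Claude

*Autonomous unpublished manuscript*

**Abstract.** Peres, Schramm, Sheffield and Wilson asked whether the Dirichlet problem for the infinity Laplacian has a unique solution when the source $f$ is merely nonnegative. We show that it need not, in every dimension $n\ge3$ and every bounded domain, even if $f$ is smooth and vanishes at a single point. This holds for the normalized, non-normalized and biased operators. We also construct such an $f$ on the ball for which the values of $\varepsilon$-tug-of-war have no limit as $\varepsilon\to0$, at any starting point.

## 1. Introduction

Write $\Delta_\infty u=D^2u(\nabla u,\nabla u)$ and $\Delta^N u=|\nabla u|^{-2}\Delta_\infty u$. For $\gamma\ge0$ and $\beta\in\mathbb R$, consider
$$-|\nabla u|^\gamma\big(\Delta^Nu+\beta|\nabla u|\big)=f\ \text{ in }\Omega,\qquad u=g\ \text{ on }\partial\Omega. \tag{1.1}$$
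Solutions are viscosity solutions in $C(\overline\Omega)$. Where the gradient of a test function vanishes, the operator is replaced by its semicontinuous envelopes. The choice $(\gamma,\beta)=(0,0)$ gives the normalized infinity Laplacian, $(2,0)$ gives $\Delta_\infty$, and $(0,\beta)$ gives the operator of biased tug-of-war.

The normalized equation is the continuum version of the dynamic programming principle for tug-of-war with running payoff:
$$u_\varepsilon(x)=\tfrac12\sup_{B_\varepsilon(x)}u_\varepsilon+\tfrac12\inf_{B_\varepsilon(x)}u_\varepsilon+\tfrac12\varepsilon^2f(x). \tag{1.2}$$

### Known results

Uniqueness for $f\equiv0$ is Jensen's theorem [J]. For strictly positive $f$ it was proved by Peres, Schramm, Sheffield and Wilson [PSSW] in the normalized case, by Lu and Wang [LW] for $\Delta_\infty$, and by Armstrong, Smart and Somersille [ASS] in the biased case. Uniqueness can fail if $f$ changes sign [PSSW, LW]. In the normalized case it holds for $f+c$ for all but countably many constants $c$ [AS].

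The case $f\ge0$ was posed as a question in [PSSW]. Armstrong and Smart repeated it as Open Problem 7.1 of [AS] and expected a positive answer.

The discrete theory supported that expectation. Well-posedness of (1.2) for $\inf f>0$ goes back to [PSSW], and Liu and Schikorra [LS] proved it by game trees for biased games in great generality. For $f\ge0$ it was proved in [AS] for a game modified near the boundary. Han and Wang [HW] then showed that (1.2) itself has a unique bounded solution for bounded $f\ge0$ and bounded boundary data, and that this solution is the value of the game. They also proved convergence along subsequences as $\varepsilon\to0$. The whole family converges if $f\equiv0$, or if $f$ is uniformly continuous and $\inf f>0$ [PSSW].

### New results

**Theorem 1.** *Let $n\ge3$, let $\Omega\subset\mathbb R^n$ be bounded and open, and let $x_0\in\Omega$, $\gamma\ge0$, $\beta\in\mathbb R$ and $M>2$. There is $f\in C^\infty(\mathbb R^n)$, with $f(x_0)=0$ and $f>0$ elsewhere, such that for every $g\in C(\partial\Omega)$ with $|g|\le1$ and every $c\in[2,M]$, problem (1.1) has a solution with $u(x_0)=c$.*

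So the answer to the question is no, and the solutions can be arbitrarily far apart. Two further items in [AS, §7] are settled as a consequence:

- Conjecture 7.2 is false, since it implies a positive answer to Problem 7.1.
- Problem 7.3 asks whether the minimal and maximal discrete solutions converge to the minimal and maximal solutions of the PDE. They need not, since for $f\ge0$ the two discrete solutions coincide.

One might still hope that the game selects a distinguished solution. This also fails.

**Theorem 2.** *Let $B$ be the unit ball of $\mathbb R^n$, $n\ge3$. There is $f\in C^\infty(\mathbb R^n)$, with $f(0)=0$ and $f>0$ elsewhere, such that the bounded solutions of (1.2) in $B$ with $u_\varepsilon=0$ outside $B$ satisfy*
$$\liminf_{\varepsilon\to0}u_\varepsilon(x)<\limsup_{\varepsilon\to0}u_\varepsilon(x)\qquad\text{for every }x\in B.$$

### The mechanism

For a periodic function $w$ of two variables, $\Delta_\infty w$ need not have mean zero. We use this to build a source that oscillates rapidly across a family of curves and varies slowly along them. A function whose gradient follows the curves exactly feels a large effective source. A function whose gradient is slightly tilted feels only the mean of the source, which can be arbitrarily small.

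We place such a source in a thin spherical shell. The same source can then double a large slope or a small one. Stacking infinitely many shells around $x_0$ produces a steep solution and a shallow one, both flat at $x_0$.

The construction needs two directions transverse to the gradient. In one variable, $\Delta_\infty w=((w')^3/3)'$ has mean zero. We do not settle the case $n=2$.

The correctors below follow Evans's perturbed test function method [E], with the scaling of Aronsson's solution $|x|^{4/3}-|y|^{4/3}$. Effective coefficients that depend discontinuously on the gradient direction also occur in Morfe's work on level set equations [M].

## 2. A periodic lemma

Let $\mathbb T^2=\mathbb R^2/\mathbb Z^2$, and let $\langle\cdot\rangle$ denote the mean over $\mathbb T^2$. A *cell pair* $(w,q)$ consists of $w\in C^\infty(\mathbb T^2)$ and a trigonometric polynomial $q$ such that
$$q>0,\qquad q\ge1-\Delta_\infty w .$$

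**Lemma 3.**
(a) *There are cell pairs with $\langle q\rangle$ arbitrarily small.*
(b) *There is a cell pair with $\langle q\rangle<1$ and $\frac12(\max q+\min q)<1$.*

*Proof.* (a) Let $d(y)=\operatorname{dist}(y,\mathbb Z^2)<1$ and $w_0=e^{1-d}$. On the open set of full measure where $d$ is smooth, $\Delta_\infty w_0=e^{3(1-d)}\ge1$.

Since $d^2-|y|^2$ is concave, $D^2d\le d^{-1}I$ away from the lattice, in the sense of distributions. Near lattice points $d\in W^{2,1}$. Hence $D^2w_0\ge-e\,d^{-1}I$ on all of $\mathbb T^2$. Note that $d^{-1}\in L^1(\mathbb T^2)$.

Let the subscript $\tau$ denote mollification at scale $\tau$. Since $|\nabla w_\tau|\le e$,
$$0\le(1-\Delta_\infty w_\tau)_+\le1+e^3(d^{-1})_\tau .$$
As $\tau\to0$, the middle term tends to zero almost everywhere and the right side converges in $L^1$. Thus $\langle(1-\Delta_\infty w_\tau)_+\rangle\to0$. Take $w=w_\tau$, and let $q$ be a trigonometric polynomial slightly larger than $(1-\Delta_\infty w)_+$.

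(b) Choose a smooth, odd, 1-periodic function $p$ with $|p|\le1$, $p'\ge-3$ and $p(1/10)=1$. Then $p^2p'\ge-3$. Also $\int_0^{1/10}p^2p'=1/3$, so $\max p^2p'\ge10/3$. Choose a smooth periodic $b\not\equiv0$ supported in $\{p'<0\}$, and set
$$w(y)=\int_0^{y_1}p+\tau\, b(y_1)\cos2\pi y_2 .$$
For small $\tau>0$ we have $\max\Delta_\infty w+\min\Delta_\infty w>0$. Integration by parts gives
$$\langle\Delta_\infty w\rangle=\langle 2w_1w_2w_{12}\rangle=-\langle w_{11}w_2^2\rangle=-2\pi^2\tau^2\int_0^1p'b^2>0 .$$
Multiply $w$ by a small positive constant so that $|\Delta_\infty w|<1$, and take $q$ slightly larger than $1-\Delta_\infty w$. ∎

## 3. One shell

Fix $n\ge3$ and a cell pair, and put $\theta=\langle q\rangle$. Write $r=|x|$ and $\omega=x/r$. Constants in this section are independent of the parameters $h$ and $\delta$.

**Proposition 4.** *There are $C,h_0>0$ and $N_0\ge2$ with the following property. Let $0<h\le h_0$, $0<\delta\le h^{N_0}$ and $S=\{1\le r\le1+h\}$. Then there are smooth functions $\Phi,P,Q,F^0,F$ on $\mathbb R^n\setminus\{0\}$, with $\Phi$ and $F^0$ independent of $\delta$, such that:*

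1. *Outside a compact subset of the interior of $S$, we have $F=F^0=0$ and $\Phi=P=Q$. This common value is $r-1$ for $r\le1$ and $2(r-1)-h/2$ for $r\ge1+h$.*
2. *Each $Z\in\{\Phi,P,Q\}$ satisfies $\partial_rZ\ge\frac12$ and $|\nabla Z|\le3$.*
3. *$F\ge0$, and*
$$\Delta^NP\le F+Ch,\qquad \Delta^NQ\ge F/\theta-Ch .$$
4. *On $S$, the derivatives of order $\ell\ge0$ of all five functions are bounded by $C_\ell\delta^{-C_\ell}$.*
5. *$0\le F^0\min q\le F\le F^0\max q$. Every point of $S$ is within $C\delta$ of a point of $S$ where $F=F^0\min q$. Every ray from the origin contains a point where $F^0\ge1/h$.*
6. *If $e$ is the unit vector in the direction of $\nabla\Phi+\lambda\omega$, with $\lambda\ge0$, then $D^2\Phi(e,e)\ge F^0-Ch$.*

Properties 5 and 6 are needed only for Theorem 2.

*Proof.* **Step 1: doubling the slope with a source in three disjoint patches.** Choose an even function $0\le\mu\in C_c^\infty(-\frac1{10},\frac1{10})$ with $\int\mu^3=1$. Choose smooth functions $\alpha_\pm\ge0$ on $\mathbb S^{n-1}$, compactly supported in $\{\pm\omega_n>-\frac12\}$, with $\alpha_+^3+\alpha_-^3=1$. Put $t=(r-1)/h$ and
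$$\chi(t,\omega)=2^{-1/3}\alpha_+(\omega)\big[\mu(t-\tfrac14)+\mu(t-\tfrac34)\big]+\alpha_-(\omega)\,\mu(t-\tfrac12).$$
The three terms have disjoint supports. Hence $\int\chi^3dt=1$ and $\int t\chi^3dt=\frac12$ for every $\omega$. Define
$$\varphi(t,\omega)=t+\int_0^t(t-\tau)\chi^3(\tau,\omega)\,d\tau,\qquad \Phi=h\varphi,\qquad F^0=\partial_r^2\Phi=h^{-1}\chi^3 .$$
Then $\Phi$ has the values required in property 1, and $F^0\ge1/h$ somewhere on every ray. Outside $S$ the inequalities to be proved are immediate, so we work on $S$.

There $1\le\varphi_t\le2$ and
$$\nabla\Phi=\varphi_t\,\omega+\frac hr\nabla_{\mathbb S}\varphi,\qquad D^2\Phi=F^0\,\omega\otimes\omega+R,\qquad |R|\le C,\quad R(\omega,\omega)=0 .$$
A unit vector $e=\omega+O(h)$ satisfies $e\cdot\omega=1+O(h^2)$. Since $F^0=O(1/h)$, it follows that
$$D^2\Phi(e,e)=F^0+O(h)\qquad\text{for unit vectors }e=\omega+O(h). \tag{3.1}$$
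This proves property 6. It also gives $\Delta^N\Phi=F^0+O(h)$.

**Step 2: two functions constant along gradient lines.** Parametrized by $t$, the gradient lines of $\Phi$ solve
$$\frac{d\omega}{dt}=\frac{h^2\,\nabla_{\mathbb S}\varphi}{(1+ht)^2\varphi_t}.$$
Let $\Pi(t,\omega)\in\mathbb S^{n-1}$ be the position at time $0$ of the solution through $(t,\omega)$. By smooth dependence on parameters, $\Pi=\omega+O(h^2)$ in $C^\ell([0,1]\times\mathbb S^{n-1})$ for each $\ell$.

Let $\mathcal O$ be the union of the three disjoint patches $\{|t-t_i|<\frac1{10},\ \pm\omega_n>-\frac12\}$, with sign $+$ for $t_i=\frac14,\frac34$ and sign $-$ for $t_i=\frac12$. It contains $\operatorname{supp}\chi$. On each patch define
$$Y=\frac{(\Pi_1,\Pi_2)}{1\pm\Pi_n}\in\mathbb R^2 .$$
These are two of the $n-1$ stereographic coordinates of $\Pi$. This is where we use $n\ge3$.

Stereographic projection is conformal, and $\partial_rY=O(h)$. With $DY$ denoting the derivative in $x$, we therefore have on $\mathcal O$
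$$DY\,\nabla\Phi=0,\qquad G:=DY\,DY^T=\kappa^2\big(I+O(h^2)\big),\qquad \kappa=\frac1{r(1\pm\omega_n)} . \tag{3.2}$$
Set
$$F=F^0\,q(Y/\delta).$$
Here and below, functions with compact support in $\mathcal O$ are extended by zero.

To finish property 5, we must check the density statement. If $F^0(x)=0$, the point $x$ itself will do. Otherwise $x$ is at distance at least $h/C$ from $\partial\mathcal O$. Choose $v\in\mathbb R^2$ with $|v|\le\delta$ and $q((Y(x)+v)/\delta)=\min q$. Following the vector field $DY^TG^{-1}v$ for unit time changes $Y$ by $v$ and moves $x$ by at most $C\delta$.

In the next two steps, $O_*(\tau)$ denotes a quantity bounded by $Ch^{-C}\tau$. Periodic functions and their derivatives are evaluated at $Y/\delta$.

**Step 3: the aligned function.** Define
$$P=\Phi-\delta^{4/3}E_1\,w(Y/\delta),\qquad E_1=h^{-1/3}\chi\,|\nabla\Phi|^{2/3}\kappa^{-4/3}.$$
The amplitude $E_1$ is smooth, and $E_1^3\kappa^4=F^0|\nabla\Phi|^2$. Differentiating and using $DY\,\nabla\Phi=0$, we find
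$$\begin{aligned}
\nabla P&=\nabla\Phi+O_*(\delta^{1/3}),\\
DY\,\nabla P&=-\delta^{1/3}E_1\,G\nabla w+O_*(\delta^{4/3}),\\
D^2P&=D^2\Phi-\delta^{-2/3}E_1\,DY^TD^2w\,DY+O_*(\delta^{1/3}).
\end{aligned}$$
Consequently
$$\Delta_\infty P=\Delta_\infty\Phi-E_1^3\,D^2w(G\nabla w,G\nabla w)+O_*(\delta^{1/3}).$$
Suppose $\delta$ is at most a large power of $h$, so that $|\nabla P|\ge\frac12$. By (3.1), (3.2) and $h^2F^0=O(h)$,
$$\Delta^NP=F^0(1-\Delta_\infty w)+O(h)+O_*(\delta^{1/3})\le F+O(h)+O_*(\delta^{1/3}). \tag{3.3}$$

**Step 4: the tilted function.** Let $\xi=(1,\sqrt2)$. The trigonometric polynomial $q/\theta-1$ has mean zero, and $\xi\cdot k\ne0$ for $k\in\mathbb Z^2\setminus\{0\}$. So there is a trigonometric polynomial $z$ with
$$D^2z(\xi,\xi)=q/\theta-1 .$$
Fix a cutoff $\zeta(t,\omega)$, compactly supported in $\mathcal O$ and equal to $1$ near $\operatorname{supp}\chi$. Put
$$\Psi=\Phi+h^3\zeta\,\xi\cdot Y .$$
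The added term has gradient $O(h^2)$ and Hessian $O(h)$. Hence (3.1) gives $\Delta^N\Psi=F^0+O(h)$. Near $\operatorname{supp}\chi$ we have the exact identity $DY\,\nabla\Psi=h^3G\xi$. Define
$$Q=\Psi+\delta^2E_2\,z(Y/\delta),\qquad E_2=h^{-6}\kappa^{-4}F^0|\nabla\Psi|^2 .$$
Then $\nabla Q=\nabla\Psi+O_*(\delta)$ and $D^2Q=D^2\Psi+E_2\,DY^TD^2z\,DY+O_*(\delta)$. Therefore
$$\begin{aligned}
\Delta^NQ&=\Delta^N\Psi+\kappa^{-4}F^0\,D^2z(G\xi,G\xi)+O_*(\delta)\\
&=F^0\big(1+D^2z(\xi,\xi)\big)+O(h)+O_*(\delta)\\
&=F/\theta+O(h)+O_*(\delta).
\end{aligned} \tag{3.4}$$

Choose $N_0$ so large that all the $O_*$ errors are $O(h)$, and then choose $h_0$ small. Properties 2 and 3 follow from the gradient expansions, (3.3) and (3.4). Property 1 holds because all perturbations are compactly supported in $\mathcal O$. Property 4 holds because each derivative of $\Phi,\Psi,F^0,Y,E_1,E_2$ is bounded by a constant times a power of $1/h$, and $\delta\le h$. ∎

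## 4. Stacking the shells

Fix a cell pair and a number $K>0$. Let $j_0\ge4$ satisfy $j_0^{-2}\le h_0$ and $C/j_0\le K/8$, with $C$ from Proposition 4. For $j\ge j_0$ put $r_j=1/j$ and $s_j=2^{-j}$. Take positive parameters with
$$h_j\le j^{-2},\qquad\delta_j\le h_j^{N_0},\qquad\log(1/\delta_j)=o(j). \tag{4.1}$$
Let $\Phi_j,P_j,Q_j,F_j^0,F_j$ be the corresponding functions from Proposition 4. From now on, the letters without subscripts denote the sums
$$\begin{aligned}
Z(x)&=\sum_{j\ge j_0}s_j\big[r_jZ_j(x/r_j)-(|x|-r_j)\big]&&(Z=\Phi,P,Q),\\
Z(x)&=\sum_{j\ge j_0}s_jr_j^{-1}Z_j(x/r_j)&&(Z=F^0,F).
\end{aligned}$$
The $j$th term vanishes for $|x|\le r_j$. By property 4 and (4.1), its $C^\ell(B_2)$ norm is at most $2^{-j+o(j)}$ for each $\ell$. Hence all five sums are smooth on $\mathbb R^n$ and vanish to infinite order at $0$.

Let $A_j=\{r_j\le|x|<r_{j-1}\}$ for $j>j_0$, and let $A_{j_0}=\{r_{j_0}\le|x|<2\}$. Define the step function $s(x)=s_j$ on $A_j$. The annulus $A_j$ contains the shell
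$$S_j=\{r_j\le|x|\le r_j(1+h_j)\}.$$
Outside the shells, $\Phi=P=Q$ is radial.

On $A_j$, each $Z\in\{\Phi,P,Q\}$ equals $s_jr_jZ_j(x/r_j)$ plus a constant, because $\sum_{i>j}s_i=s_j$. The rescaled error in properties 3 and 6 is $Cs_jh_j/r_j\le Ks_j/8$. So on $B_2\setminus\{0\}$,
$$\partial_rZ\ge\frac s2,\qquad|\nabla Z|\le3s,\qquad\Delta^NP\le F+\frac{Ks}8,\qquad\Delta^NQ\ge\frac F\theta-\frac{Ks}8 . \tag{4.2}$$

We absorb the errors by the standard device of composing with concave and convex functions. The functions $\Phi,P,Q$ map $A_j$ onto the same interval $I_j$. If $d_j\ge j^{-2}$ is the width of $A_j$, then $s_jd_j\le|I_j|\le2s_jd_j$.

Choose a smooth function $\nu$ on $\bigcup I_j$ that decreases from $2^{j+1}$ to $2^j$ across $I_j$ and satisfies $|\nu'|\le Cj^24^j$ there. Then $\int\nu\le4\sum d_j=8$. Define
$$\phi_\pm(\tau)=\int_0^\tau\exp\Big(\pm K\int_0^\sigma\nu\Big)d\sigma,\qquad U=\phi_-(P),\qquad V=\phi_+(Q).$$
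Thus
$$\phi_\pm''=\pm K\nu\phi_\pm',\qquad e^{-8K}\le\phi_-'\le1\le\phi_+'\le e^{8K}. \tag{4.3}$$
We have $\Delta^N(\phi\circ Z)=\phi'\Delta^NZ+\phi''|\nabla Z|^2$ and $\nu(Z)|\nabla Z|^2\ge s/4$. Together with (4.2), this gives
$$\Delta^NU\le\phi_-'(P)\Big(F-\frac{Ks}8\Big),\qquad\Delta^NV\ge\phi_+'(Q)\Big(\frac F\theta+\frac{Ks}8\Big) \tag{4.4}$$
in $B_2\setminus\{0\}$. The functions $U$ and $V$ are smooth and positive there, and both are $o(|x|^2)$ at the origin.

## 5. Proof of Theorem 1

Set $\mathcal MW=|\nabla W|^\gamma(\Delta^NW-\beta|\nabla W|)$. Then $u=c-W$ solves the equation in (1.1) exactly when $\mathcal MW=f$. The operator $\mathcal M$ is positively homogeneous of degree $1+\gamma$.

We need a standard existence result (compare [LW, AS, ASS]). We recall the argument because we apply it to a punctured domain.

**Lemma 5.** *Let $D$ be bounded and open, and let $f$ be bounded and continuous. For any continuous data on $\partial D$, the equation $\mathcal MW=f$ has a solution $W\in C(\overline D)$ with those boundary values.*

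*Proof.* Let $\psi(\rho)=1-e^{-(1+|\beta|)\rho}$, so that $\psi''+|\beta|\psi'=-\psi'$. For $y\in\overline D$ put $\psi_y=\Lambda\psi(|\cdot-y|)$. For all large $\Lambda$, we have $\mathcal M\psi_y<-\sup|f|$ and $\mathcal M(-\psi_y)>\sup|f|$ in $D\setminus\{y\}$. After adding constants, these functions give upper and lower barriers at every $y\in\partial D$.

Consider the subsolutions $Z\in C(\overline D)$, meaning $\mathcal MZ\ge f$, that lie below the data on $\partial D$ and above one fixed lower barrier. They lie below every upper barrier, since the barriers are smooth and strict. Comparison with $Z(y)+\psi_y$ in punctured balls shows that they are locally equi-Lipschitz. Their supremum is therefore continuous on $\overline D$ and attains the data. It is a solution by Perron's argument [CIL, §4]. ∎

A dilation only rescales $\beta$ and $f$. So we may assume that $x_0=0$ and $B_\rho\subset\Omega\subset B_1$ for some $\rho>0$. Set
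$$K=8(1+3|\beta|),\qquad\Gamma=3(M+1)e^{16K}/\rho .$$
By Lemma 3(a), choose a cell pair with $\theta\le6^{-\gamma}\Gamma^{-1-\gamma}$. Carry out the construction of §4 with $j_0\ge4/\rho$, $h_j=j^{-2}$ and $\delta_j=h_j^{N_0}$. By (4.2)–(4.4) and the choice of $K$,
$$\mathcal MU\le(3s)^\gamma F,\qquad\mathcal MV\ge(s/2)^\gamma(F/\theta+s). \tag{5.1}$$

All the shells lie in $B_{\rho/2}$, and outside that ball $\Phi=P=Q$ has radial slope $2s_{j_0}$. Hence $\rho s_{j_0}\le\Phi\le3s_{j_0}$ on $\partial\Omega$. With $b=e^{-8K}/(3s_{j_0})$ and $a=\Gamma b$, (4.3) gives
$$bV\le1,\qquad aU\ge M+1\qquad\text{on }\partial\Omega. \tag{5.2}$$

Define
$$f=a^{1+\gamma}(3s)^\gamma F+f_0,\qquad f_0=c_0e^{-1/|x|^2},$$
where $c_0>0$ is so small that $f_0<b^{1+\gamma}(s/2)^\gamma s$ on $B_2\setminus\{0\}$. Since $s$ is constant on each shell, $s^\gamma F$ is smooth for the same reason as $F$. So $f$ is smooth, vanishes at $0$, and is positive elsewhere. By (5.1) and the choice of $\theta$,
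$$\mathcal M(aU)<f<\mathcal M(bV)\qquad\text{in }D:=\Omega\setminus\{0\}. \tag{5.3}$$

Let $|g|\le1$ and $c\in[2,M]$. By Lemma 5 there is a solution of $\mathcal MW=f$ in $D$ with $W(0)=0$ and $W=c-g$ on $\partial\Omega$. By (5.2), $bV\le W\le aU$ on $\partial D$. By (5.3) and the definition of viscosity solution, neither $W-aU$ nor $bV-W$ has a local maximum in $D$. Therefore
$$0\le bV\le W\le aU\qquad\text{in }\overline\Omega .$$

In particular $W=o(|x|^2)$ at the origin. A test function touching $W$ from above at $0$ thus has zero gradient and nonnegative Hessian. One touching from below has zero gradient and nonpositive Hessian. Since $f(0)=0$, both viscosity inequalities hold at $0$.

Hence $u=c-W$ solves (1.1) in all of $\Omega$, and $u(0)=c$. ∎

## 6. Proof of Theorem 2

Define
$$\Delta^\varepsilon Z(x)=\varepsilon^{-2}\Big(\sup_{B_\varepsilon(x)}Z+\inf_{B_\varepsilon(x)}Z-2Z(x)\Big).$$
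Then (1.2) says that $\Delta^\varepsilon(-u_\varepsilon)=f$ in $B$.

**Lemma 6.**
(a) *Let $Z_1,Z_2$ be bounded on $B_{1+\varepsilon}$, with $\inf_B(\Delta^\varepsilon Z_1-\Delta^\varepsilon Z_2)>0$. Then $\sup_B(Z_1-Z_2)\le\sup_{B_{1+\varepsilon}\setminus B}(Z_1-Z_2)$.*

(b) *Suppose $\sigma=|\nabla Z(x)|>0$ and $|D^2Z|,|D^3Z|\le\Lambda\sigma$ on $\overline{B_\varepsilon(x)}$, where $1\le\Lambda\le1/(2\varepsilon)$. Then $|\Delta^\varepsilon Z(x)-\Delta^NZ(x)|\le C\Lambda^2\sigma\varepsilon$.*

(c) *$\Delta^\varepsilon|x|^2\ge1$ everywhere.*

*Proof.* (a) Let $k>0$ be the infimum and let $T=\sup_{B_{1+\varepsilon}}(Z_1-Z_2)$. For $x\in B$ we have $k\varepsilon^2\le2T-2(Z_1-Z_2)(x)$. So the supremum over $B$ is smaller than $T$.

(b) Let $e=\nabla Z(x)/\sigma$. The gradient does not vanish on the closed ball. So the maximum is attained at a boundary point $x+\varepsilon e_+$, where $e_+$ is the direction of $\nabla Z$ at that point. Thus $|e_+-e|\le2\Lambda\varepsilon$ and $e\cdot e_+=1+O(\Lambda^2\varepsilon^2)$. By Taylor's formula, the maximum equals
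$$Z(x)+\varepsilon\sigma+\tfrac12\varepsilon^2\Delta^NZ(x)+O(\Lambda^2\sigma\varepsilon^3).$$
The same formula holds for the minimum, with $-\varepsilon\sigma$ in place of $\varepsilon\sigma$.

(c) This is a direct computation. ∎

### Choice of parameters

Take the cell pair of Lemma 3(b), and put
$$\vartheta=\max\{\theta,\tfrac12(\max q+\min q)\}<1 .$$
Define $K>0$ by $\vartheta e^{17K}=1$. Take $j_0$ as in §4, and so large that $(1-6/j_0)e^K>1$.

Let $N_1=2N_0$ and $N_{m+1}=3mN_0N_m$ for $m\ge1$. Put $J_0=j_0-1$, and choose integers $J_m\ge4J_{m-1}$ with $\log J_m\ge N_{m+1}$. Define
$$\varepsilon_m=J_m^{-mN_m},\qquad\delta_j=j^{-N_m}\quad(J_{m-1}<j\le J_m),$$
$$h_j=\begin{cases}\varepsilon_m^3&\text{if }j=J_m+1\text{ with }m\text{ odd},\\ j^{-2}&\text{otherwise.}\end{cases}$$
For $m\ge1$ and $j>J_m$ we have $\delta_j\le\varepsilon_m^{3N_0}$ and $\log(1/\delta_j)\le(\log j)^2$. It follows that (4.1) holds. Carry out the construction of §4, and set
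$$f=F+f_0,\qquad f_0=c_0e^{-1/|x|^2},$$
with $c_0>0$ so small that $f_0\le\vartheta Ks/16$ on $B_2\setminus\{0\}$.

Let $\Phi_*,U_*,V_*$ be the constant values of $\Phi,U,V$ on $\partial B$. We will prove that, in $B$,
$$\liminf_{m\text{ odd}}u_{\varepsilon_m}\ge U_*-U,\qquad\limsup_{m\text{ even}}u_{\varepsilon_m}\le\vartheta(V_*-V). \tag{6.1}$$

This implies the theorem. Outside the shells, $P=Q<\Phi_*$ in $B$. On the shells, $0\le P,Q\le6s_{j_0}/j_0$, while $\Phi_*\ge s_{j_0}$. So $\Phi_*-Q<e^K(\Phi_*-P)$ throughout $B$. By (4.3),
$$\vartheta(V_*-V)\le\vartheta e^{8K}(\Phi_*-Q)<e^{-8K}(\Phi_*-P)\le U_*-U .$$

To prove (6.1), write $J=J_m$, $\varepsilon=\varepsilon_m$ and $L=J^{N_m}$, so that $\varepsilon=L^{-m}$. Constants are now independent of $m$, and $o(\cdot)$ refers to $m\to\infty$, uniformly in $x$. For every fixed $C$,
$$L^C\varepsilon\to0,\qquad\varepsilon^{-C}=2^{o(J)}. \tag{6.2}$$

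For $j\le J$ we have $\delta_j\ge1/L$. By property 4 and the bounds on $\nu$ and $\nu'$, the derivatives of $U,V,F$ of orders one to three are at most $L^Cs$ in the region $|x|\ge r_{J+1}(1+h_{J+1})$. Also, $s$ varies by at most a factor of $2$ on $B_\varepsilon(x)$ whenever $|x|\ge r_{3J}$.

### Odd $m$: a large value

Here the shell $S_{J+1}$ is much thinner than one step, so the source on it is very high. The maximizing player profits by landing on it.

Put $\sigma=s_{J+1}$ and $R=r_{J+1}$. Let $Z_0=U$ for $|x|\ge R$, and let $Z_0=U|_{\partial B_R}+\sigma(R^2-|x|^2)$ for $|x|<R$. This function is $3\sigma$-Lipschitz on $B_{r_J}$. By property 5, the set
$$\Sigma=\{x\in S_{J+1}:F^0(x)\ge\sigma\varepsilon^{-3}\}$$
meets every ray from the origin. Define $Z=Z_0-7\sigma\varepsilon\mathbf 1_\Sigma$. We estimate $\Delta^\varepsilon Z(x)$ for $x\in B$ in three cases.

*Case 1: $x\in\Sigma$.* Then $\Delta^\varepsilon Z(x)\le10\sigma/\varepsilon$, whereas $f(x)\ge\sigma\varepsilon^{-3}\min q$.

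*Case 2: $x\notin\Sigma$, but $B_\varepsilon(x)$ meets $\Sigma$.* Then $\Delta^\varepsilon Z(x)\le(3+3-7)\sigma/\varepsilon=-\sigma/\varepsilon$.

*Case 3: $B_\varepsilon(x)$ misses $\Sigma$.* The shell $S_{J+1}$ has thickness less than $\varepsilon^3$, and $\Sigma$ meets a ray through $x$. So the closed ball of radius $\varepsilon'=\varepsilon-\varepsilon^3$ about $x$ misses $S_{J+1}$. By the Lipschitz bound on $Z_0$,
$$\Delta^\varepsilon Z(x)=(\varepsilon'/\varepsilon)^2\Delta^{\varepsilon'}Z_0(x)+O(\varepsilon\max\{s,\sigma\}).$$
If $|x|<R$, this is at most $-\sigma+o(\sigma)$, by Lemma 6(c). If $|x|>R$, then Lemma 6(b), (6.2) and (4.4) bound it by
$$\Delta^NU+o(s)\le F-e^{-8K}Ks/8+o(s).$$

In all cases, $\inf_B(f-\Delta^\varepsilon Z)>0$ for large $m$. Lemma 6(a), applied to $-u_\varepsilon$ and $Z$, gives $u_\varepsilon\ge U_*-Z$ in $B$. Since $Z\to U$ uniformly, the first half of (6.1) follows.

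### Even $m$: a small value

Here the oscillations in the shells with $j>J$ are much finer than one step. The game then sees the average of their maximum and minimum, which is small by Lemma 3(b).

Define
$$(\widetilde V,F_+,F_-)=\begin{cases}(V,\ F,\ F)&\text{if }|x|\ge r_J,\\ (\phi_+(\Phi),\ F^0\max q,\ F^0\min q)&\text{if }|x|<r_J.\end{cases}$$
These functions are smooth away from $0$. For $J<j\le3J+1$ we have $h_j=j^{-2}$, and $\Phi_j,F_j^0$ do not depend on $\delta_j$. So property 4, applied with $\delta=h_j^{N_0}$, shows that the derivatives of $\widetilde V$ and $F_\pm$ of orders one to three are at most $L^Cs$ for all $|x|\ge r_{3J+1}$. Put
$$\eta=4^{-J},\qquad Z_0=\vartheta\widetilde V+\eta|x|^2,\qquad Z=Z_0-\tfrac12\varepsilon^2F .$$
We claim that $\Delta^\varepsilon Z\ge f+\eta/2$ in $B$ for large $m$.

*Points with $|x|<r_{3J}$.* On $B_\varepsilon(x)$, the functions $\widetilde V,F,f$ are at most $2^{-3J+o(J)}=o(\varepsilon^2\eta)$. The claim follows from Lemma 6(c).

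*Points with $r_{3J}\le|x|<1$.* Let $e$ be the direction of $\nabla Z_0(x)$. Then $\Delta^NZ_0=\vartheta D^2\widetilde V(e,e)+2\eta$.

If $|x|\ge r_J$, then $e$ differs from the direction of $\nabla V$ by $O(\eta/s)=O(2^{-J})$. So (4.4) and (6.2) give
$$D^2\widetilde V(e,e)\ge F/\theta+Ks/8-o(s).$$
If $|x|<r_J$, then $e$ is the direction of $\nabla\Phi+\lambda\omega$ for some $\lambda>0$. In particular $\nabla\Phi\cdot e\ge\partial_r\Phi\ge s/2$. Property 6 gives
$$D^2\widetilde V(e,e)=\phi_+'(\Phi)\big[D^2\Phi(e,e)+K\nu(\Phi)(\nabla\Phi\cdot e)^2\big]\ge F^0+Ks/8 .$$
In both cases
$$|\nabla Z_0(x)|\ge\vartheta s/2+2\eta r_{3J}\ge L^{-C}(s+\eta),$$
so Lemma 6(b) applies with $\Lambda$ a fixed power of $L$. By the definition of $\vartheta$, we obtain
$$\Delta^\varepsilon Z_0\ge\tfrac12(F_++F_-)+\vartheta Ks/8+2\eta-o(s+\eta). \tag{6.3}$$

By property 5, $F\le F_+$, and every point is within $C\varepsilon^3$ of the set $\{F=F_-\}$. On $B_\varepsilon(x)$, the functions $F_\pm$ vary by $o(s)$, and $Z_0$ is $C(s+\eta)$-Lipschitz. Hence
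$$\begin{aligned}
\inf_{B_\varepsilon(x)}Z&\ge\inf_{B_\varepsilon(x)}Z_0-\tfrac12\varepsilon^2F_+(x)-\varepsilon^2o(s+\eta),\\
\sup_{B_\varepsilon(x)}Z&\ge\sup_{B_\varepsilon(x)}Z_0-\tfrac12\varepsilon^2F_-(x)-\varepsilon^2o(s+\eta).
\end{aligned}$$
For the second line, evaluate $Z$ at a point of $B_\varepsilon(x)\cap\{F=F_-\}$ within $O(\varepsilon^3)$ of a maximizer of $Z_0$ on the closed ball.

Add these two inequalities to $-2Z(x)=-2Z_0(x)+\varepsilon^2F(x)$, and use (6.3). The terms $F_\pm$ cancel, leaving
$$\Delta^\varepsilon Z\ge F+\vartheta Ks/8+2\eta-o(s+\eta)\ge f+\eta .$$
This proves the claim.

Lemma 6(a), applied to $Z$ and $-u_\varepsilon$, now gives $u_\varepsilon\le\vartheta V_*-Z+o(1)$ in $B$. Since $Z\to\vartheta V$ uniformly, the second half of (6.1) follows. This proves Theorem 2. ∎

## References

- **[AS]** S. N. Armstrong, C. K. Smart, *A finite difference approach to the infinity Laplace equation and tug-of-war games*, Trans. Amer. Math. Soc. 364 (2012). Numbering as in arXiv:0906.2871.
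- **[ASS]** S. N. Armstrong, C. K. Smart, S. J. Somersille, *An infinity Laplace equation with gradient term and mixed boundary conditions*, Proc. Amer. Math. Soc. 139 (2011).
- **[CIL]** M. G. Crandall, H. Ishii, P.-L. Lions, *User's guide to viscosity solutions of second order partial differential equations*, Bull. Amer. Math. Soc. 27 (1992).
- **[E]** L. C. Evans, *The perturbed test function method for viscosity solutions of nonlinear PDE*, Proc. Roy. Soc. Edinburgh Sect. A 111 (1989).
- **[HW]** F. Han, T. Wang, *Discrete infinity Laplace equations on graphs and tug-of-war games*, arXiv:2311.01915.
- **[J]** R. Jensen, *Uniqueness of Lipschitz extensions: minimizing the sup norm of the gradient*, Arch. Rational Mech. Anal. 123 (1993).
- **[LS]** Q. Liu, A. Schikorra, *A game-tree approach to discrete infinity Laplacian with running costs*, arXiv:1305.7372.
- **[LW]** G. Lu, P. Wang, *Inhomogeneous infinity Laplace equation*, Adv. Math. 217 (2008).
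- **[M]** P. S. Morfe, *On the homogenization of second order level set PDE in periodic media*, arXiv:2011.15062.
- **[PSSW]** Y. Peres, O. Schramm, S. Sheffield, D. B. Wilson, *Tug-of-war and the infinity Laplacian*, J. Amer. Math. Soc. 22 (2009).
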